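\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Exp}{Example}

\def\RR{{\mathbf R}}
\def\SS{{\mathbf S}}
\def\MM{{\mathcal{M}}}
\def\AA{{\mathcal{A}}}
\def\PP{{\mathcal{P}}}
\def\HH{{\vec{H}}}
\def\tn{{\widetilde{\nabla}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The ambient dimension of ancient flows]{An asymptotically sharp bound for the ambient dimension of ancient mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

Abstract: We show that an $n$-dimensional ancient mean curvature flow with density $\Theta$ at infinity lies in an affine subspace of dimension less than $(n+5\log^2(n+2))\,\Theta$. The leading term $n\Theta$ is optimal, and the flow may be singular. For minimal submanifolds we bound the codimension by $(n+O(\log^2 n))(\Theta-1)$.

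\section{Introduction} \label{s:intro}

This paper asks how many dimensions an ancient solution of mean curvature flow can occupy. The number is known to be at most a constant times the density of the solution, where the constant depends only on the dimension $n$ of the evolving submanifold. We determine the best constant up to a factor that tends to $1$ as $n\to\infty$.

\medskip

Mean curvature flow is the equation $\partial x/\partial t=\HH$ for a family $\MM=(M_t)$ of $n$-dimensional submanifolds of $\RR^{n+k}$, where $\HH$ is the mean curvature vector. The solution is ancient when it is defined for every $t<0$. Minimal submanifolds are the solutions that do not move. We work throughout with nonempty integral Brakke flows, which include the smooth properly immersed solutions, and we write $\mu_t$ for the area measure at time $t$.

\medskip

We measure the size of an ancient solution by its density at infinity,
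\[
\Theta=\sup_{t<0}\int\Phi\,d\mu_t,\qquad \Phi(x,t)=(-4\pi t)^{-n/2}e^{|x|^2/4t}.
\]
A plane has $\Theta=1$. Two other measures of size have been used for this problem. One is the supremum $V_\MM$ of Ecker's ratios $\AA(\MM\cap E_r)/r^n$, recalled in section \ref{s:prelim}. The other is the entropy $\sup_t\lambda(M_t)$, a supremum of Gaussian areas over all centers and scales. Both are at least $\Theta$, by Lemma \ref{l:ecker} and by definition respectively. So either can replace $\Theta$ in our main theorem.

\begin{Thm} \label{thm1}
Let $\MM$ be an ancient solution of dimension $n\ge1$ in $\RR^{n+k}$ with $\Theta<\infty$. Then all the $M_t$ lie in one affine subspace, whose dimension $N$ satisfies
\begin{equation} \label{main}
N+1\le\bigl(n+5\log^2(n+2)\bigr)\,\Theta
\end{equation}
and
\begin{equation} \label{main2}
N\le(n+1)\Bigl(\bigl(1+\tfrac1n\bigr)^n\,\Theta-1\Bigr).
\end{equation}
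\end{Thm}

For every $n$ and every positive integer $\Theta$ there is a solution that needs $N+1=(n+1)\Theta$; see Example \ref{e:planes}. The best coefficient in \eqref{main} is therefore $n+O(\log^2n)$. Inequality \eqref{main2} is the better one in low dimensions, but for large $n$ and $\Theta$ it loses a factor $e$. Removing this factor is the main work of the paper.

\medskip

The first bound of this kind is due to Calle \cite{C}, who adapted ideas of Colding and Minicozzi \cite{CM1} and obtained the dimension $(n+1)\frac{n}{n-1}2^{5n+12}V_\MM$. Colding and Minicozzi \cite{CM2} later proved $N\le C_n\sup_t\lambda(M_t)$ with an unspecified constant. They conjectured that the optimal constant satisfies $C_n\lambda(\SS^1)<n+2$. A plane rules out this exact inequality for $n\ge4$, but Theorem \ref{thm1} confirms the linear growth that it predicts. Stryker and Sun \cite{SS} conjectured the value of $C_1$, a question we do not settle. Recently S. Wang \cite{W} used a heat trace estimate to prove $N\le\frac{27}{4}\lambda-3$ for closed embedded self-shrinking surfaces. Inequality \eqref{main2} extends his bound to all ancient solutions and all $n$.

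\medskip

For solutions that do not move we can subtract the contribution of a plane exactly. Set
\[
\kappa_n=\int_0^1\frac{(1-q)^{n-1}}{1+q}\Bigl(1-q+q\log q-\tfrac12\,q\log^2q\Bigr)\,dq.
\]

\begin{Thm} \label{thm2}
A stationary integral $n$-varifold in $\RR^{n+k}$ with density $\Theta<\infty$ at infinity lies in an affine subspace whose dimension $N$ satisfies
\[
N-n\le\kappa_n^{-1}\,(\Theta-1).
\]
Here $\kappa_n>0$ for all $n$, and $\kappa_n^{-1}\le n+5\log^2(n+2)$ for $n\ge30$.
\end{Thm}

By Example \ref{e:planes}, no coefficient smaller than $n+1$ is possible. Applied to a cone, the theorem says that a closed minimal immersion $\Sigma^{n-1}\to\SS^{n-1+k}$ that lies in no hyperplane has
\begin{equation} \label{sphere}
|\Sigma|\ge(1+\kappa_nk)\,|\SS^{n-1}|,\qquad \kappa_n\sim1/n.
\end{equation}
Such estimates begin with Cheng, Li and Yau \cite{CLY}. Ge and Li \cite{GL} have one with a coefficient of order $n^{-5}$ in place of $\kappa_n$. P. Wang and Xie \cite{WX} bound the volume ratio from below by a quantity asymptotic to $e^{-1}(2+k/n)$. For large $n$, \eqref{sphere} improves both. It does not supersede the low-dimensional estimates of \cite{WX}, or the sharp bound for $k=1$ in the preprint \cite{O}.

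\medskip

Section \ref{s:prelim} contains the monotonicity formulas that we need and some examples. In section \ref{s:structure} we state a bound for spaces of solutions of the heat equation, which implies Theorem \ref{thm1}, and we outline its proof and the origin of the ideas. Section \ref{s:general} develops the spectral theory of a single time slice. The theorems are proved in section \ref{s:proof}.

\section{Preliminaries} \label{s:prelim}

We write $D$ for the gradient in $\RR^{n+k}$, $\nabla$ and $D^\perp$ for its tangential and normal parts, and $\dv$ for the tangential divergence. Also $y_+=\max(y,0)$.

An ancient integral Brakke flow is a family of Radon measures $(\mu_t)_{t<0}$, with supports $M_t$, that has the following properties. For almost every $t$, $\mu_t$ is the weight of an integral $n$-varifold with a mean curvature vector $\HH$, so that
\begin{equation} \label{firstvar}
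\int\dv X\,d\mu_t=-\int X\cdot\HH\,d\mu_t\qquad\text{for all }X\in C^1_c.
\end{equation}
The function $|\HH|^2$ is locally integrable in space-time. Finally, for $t_1<t_2<0$ and every nonnegative $\varphi\in C^1_c(\RR^{n+k}\times[t_1,t_2])$,
\begin{equation} \label{brakke}
\Bigl[\int\varphi\,d\mu_t\Bigr]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\bigl(\partial_t\varphi+D\varphi\cdot\HH-\varphi|\HH|^2\bigr)\,d\mu_t\,dt.
\end{equation}
We use Brakke's theorem \cite[Chapter 5]{B} that $\HH$ is normal to the tangent plane almost everywhere.

\medskip

Let $\Box f=\partial_tf-\dv Df$. On a smooth solution this is $(\frac{d}{dt}-\triangle)f$. Put
\[
\Phi_{t_0}(x,t)=\Phi(x,t-t_0),\qquad Z_{t_0}=\HH+\frac{x^\perp}{2(t_0-t)}.
\]
Let $f\in C^2$ be nonnegative with compact support in space. Taking $\varphi=f\Phi_{t_0}$ in \eqref{brakke} and $X=fD\Phi_{t_0}-\Phi_{t_0}Df$ in \eqref{firstvar} gives the weighted form of Huisken's monotonicity formula \cite{H}: for $t_1<t_2<\min(0,t_0)$,
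\begin{equation} \label{huisken}
\Bigl[\int f\Phi_{t_0}\,d\mu_t\Bigr]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\bigl(\Box f-f|Z_{t_0}|^2\bigr)\Phi_{t_0}\,d\mu_t\,dt.
\end{equation}

\medskip

Let $\psi_r=\log(r^n\Phi)$. The heat ball is $E_r=\{t<0,\ \psi_r>0\}$, and Ecker's quantity \cite{E} is
\[
\AA(\MM\cap E_r)=\iint_{E_r}\bigl(|\nabla\psi_r|^2+|\HH|^2\psi_r\bigr)\,d\mu_t\,dt.
\]
Kunikawa \cite{K} identified the limit of $r^{-n}\AA(\MM\cap E_r)$ with $\Theta$ when the Gaussian integrals are finite. We need one inequality, without that assumption. It follows from Ecker's computation.

\begin{Lem} \label{l:ecker}
If $\AA(\MM\cap E_r)\le V_\MM\,r^n$ for all $r>0$, then $\Theta\le V_\MM$.
\end{Lem}

\begin{proof}
Let $\eta:\RR\to[0,1]$ be smooth and zero on $(-\infty,0]$, and let $g(y)=\int_{-\infty}^y(e^{y-z}-1)\eta(z)\,dz$. Then $g,g'\ge0$, $g''-g'=\eta$ and $g'-g\le y_+$. Take $\varphi=g(\psi_r)$ in \eqref{brakke} and $X=D\varphi$ in \eqref{firstvar}. Since $\partial_t\psi_r+\dv D\psi_r=-|D\psi_r|^2$, the integrand in \eqref{brakke} can be replaced by
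\[
(g''-g')|\nabla\psi_r|^2+(g'-g)|\HH|^2-g'\,|\HH-D^\perp\psi_r|^2.
\]
As $\varphi=0$ for $t\le-r^2/4\pi$, we get $r^{-n}\int g(\psi_r)\,d\mu_t\le V_\MM$ for every $t<0$. When $r\to\infty$, $r^{-n}g(\psi_r)\to\Phi\int e^{-z}\eta(z)\,dz$. Apply Fatou's lemma, and let $\eta$ increase to $1$ on $(0,\infty)$.
\end{proof}

From now on $\Theta<\infty$. Call a nonzero measure $\mu$ \emph{admissible} if it is the weight of an integral $n$-varifold with mean curvature $\HH$ and, for every $\omega>0$,
\begin{equation} \label{admissible}
\Bigl(\frac{\omega}{\pi}\Bigr)^{n/2}\int e^{-\omega|x|^2}d\mu\le\Theta,\qquad \int|\HH|^2e^{-\omega|x|^2}d\mu<\infty.
\end{equation}

\begin{Lem} \label{l:slices}
\begin{enumerate}
\item[(a)] $\mu_t(B_\rho)\le C(n)\,\Theta\,\rho^n$ whenever $\rho^2\ge|t|$.
\item[(b)] If $u\in C^2$ has polynomial growth on $\MM$ and $\Box u=0$ almost everywhere on $\MM$, then for $t_1<t_2<\min(0,t_0)$,
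\[
\Bigl[\int u^2\Phi_{t_0}d\mu_t\Bigr]_{t_1}^{t_2}\le-\int_{t_1}^{t_2}\!\!\int\bigl(2|\nabla u|^2+u^2|Z_{t_0}|^2\bigr)\Phi_{t_0}\,d\mu_t\,dt.
\]
\item[(c)] For almost every $t$, $\mu_t$ is zero or admissible.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Let $t_1=t-\rho^2$. The function
\[
\varphi(x,t')=\bigl((2n+2)\rho^2-|x|^2-2n(t'-t_1)\bigr)_+^3
\]
has $\Box\varphi\le0$, so $\int\varphi\,d\mu_{t'}$ is nonincreasing by \eqref{firstvar} and \eqref{brakke}. Hence $\mu_t(B_\rho)\le(2n+2)^3\mu_{t_1}(B_{\sqrt{2n+2}\,\rho})$. Since $\rho^2\le|t_1|\le2\rho^2$, the definition of $\Theta$ bounds the right side by $C(n)\Theta\rho^n$.

(b) Let $\chi(x)=\chi_0(x/\rho)$, where $\chi_0$ is a fixed cutoff function and $\rho\ge1$. Then
\begin{align*}
\Box(u^2\chi^2)&=-2\chi^2|\nabla u|^2-8u\chi\,\nabla u\cdot\nabla\chi-u^2\dv D\chi^2\\
&\le-2(1-\rho^{-1})\chi^2|\nabla u|^2+C\rho^{-1}u^2.
\end{align*}
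Insert this in \eqref{huisken} and let $\rho\to\infty$, using (a) and Fatou's lemma.

(c) By (a), $\int|\Phi_{t_0}-\Phi|\,d\mu_{t_1}\to0$ as $t_1\to-\infty$. So (b) with $u=1$ gives
\[
\int\Phi_{t_0}\,d\mu_t+\int_{-\infty}^t\int|Z_{t_0}|^2\Phi_{t_0}\,d\mu_{t'}\,dt'\le\Theta.
\]
The choice $t_0=t+1/(4\omega)$ gives the first condition in \eqref{admissible}. The choices $t_0=1,2,\dots$ give the second for almost every $t$.
\end{proof}

The following examples do not move, and they show how much room is left in our estimates.

\begin{Exp} \label{e:planes}
{\it Planes}. Let $\Theta$ be a positive integer. In the $i$th factor of $(\RR^{n+1})^\Theta$ choose an affine $n$-plane that misses the origin. The union of these planes is smooth and embedded, has density $\Theta$ at infinity, and spans an affine subspace with $N+1=(n+1)\Theta$. Moving the planes to the origin gives a connected example with $N=n\Theta$. The necks of Lawlor \cite{L} are smooth connected examples with $\Theta=2$ and $N=2n$.
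\end{Exp}

\begin{Exp}
{\it Two cones}. The $j$ rays from the center of a regular simplex in $\RR^{j-1}$ through its vertices have $n=1$, $\Theta=j/2$ and $N=j-1$. The cone over the Veronese surface in $\SS^4$ has $n=3$, $\Theta=3/2$ and $N=5$. In both cases $N+1=(n+1)\Theta$ again. We do not know whether $N+1\le(n+1)\Theta$ always holds.
\end{Exp}

\section{Structure of the proof} \label{s:structure}

For real $d\ge1$, let $\PP_d$ be the space of $C^2$ functions $u$ on $\RR^{n+k}\times(-\infty,0)$ such that $\Box u=0$ almost everywhere on $\MM$ and
\[
|u(x,t)|\le C_u\bigl(1+|x|+\sqrt{|t|}\bigr)^d\qquad\text{for }x\in M_t.
\]
Functions that agree on every $M_t$ are identified. As in \cite{CM2}, growth in time is allowed. Affine functions belong to $\PP_1$, so Theorem \ref{thm1} will follow from the case $d=1$ of the next result. We write $\binom{n+d}{n}=\prod_{i=1}^n(1+d/i)$.

\begin{Thm} \label{thm3}
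Let $\MM$ be as in Theorem \ref{thm1} and let $d\ge1$. For every $q\in(0,1)$,
\begin{equation} \label{P1}
\dim\PP_d\le1+q^{-d}\bigl((1-q)^{-n}\,\Theta-1\bigr).
\end{equation}
Moreover
\begin{equation} \label{P2}
(1-\varepsilon_{n,d})\dim\PP_d\le\binom{n+d}{n}\,\Theta,
\end{equation}
where $\varepsilon_{n,d}=\bigl(\frac12\ell^2+(2d+1)\ell+\frac32\bigr)e^{-\ell}$ and $\ell=\log\frac{n+d+1}{d}$.
\end{Thm}

For integer $d$, the caloric polynomials on the planes of Example \ref{e:planes} span a space of dimension $\binom{n+d}{n}\Theta$. So \eqref{P2} is asymptotically sharp for each such $d$ as $n\to\infty$.

\medskip

The proof concerns the operators
\[
A_\omega=-\triangle+\tfrac14|\HH|^2+\omega^2|x|^2,\qquad\omega>0,
\]
on a single time slice. We write their eigenvalues as $\omega(n+2\gamma_j)$ and call the $\gamma_j$ \emph{levels}. On a plane through the origin the levels are the degrees of the Hermite polynomials. There are three steps.

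First, $L$ independent functions in $\PP_d$ give a slice on which the lowest $L$ levels have mean at most $d$. This uses the growth of a Gram determinant, as in \cite{CM1} and \cite{CM2}.

Second, comparison with the Mehler kernel gives $(1-q)^n\sum q^{\gamma_j}\le\Theta$. This is the method of \cite{CLY}, carried out for closed shrinking surfaces in \cite{W}. These two steps prove \eqref{P1}. For $d=1$ they lose a factor $e$, because they discard all the higher levels.

Third, we show that low levels force the existence of higher ones. We use commutator sum rules and symmetrization in the manner of Harrell and Stubbe \cite{HS}; for submanifolds see \cite{EHI}. As in Stubbe \cite{S}, we also vary a parameter in the operator. The usual quadratic inequality derived from such rules was combined with heat traces in \cite{WX}, but its gain disappears in high dimensions. We prove instead a differential-difference inequality for traces that is an identity on a plane (Lemmas \ref{l:pair} and \ref{l:source}). We apply it to $(1-q)^nq^\gamma$, replaced for $\gamma<d$ by its quadratic Taylor polynomial at $d$. The replacement produces a nonnegative source term whose total integral is at most $\Theta$. Each of the $L$ low levels contributes, on average, almost $\binom{n+d}{n}^{-1}$ to that integral.

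\section{General constructions} \label{s:general}

In this section $\mu$ is a fixed admissible measure. Integrals, norms and inner products are taken with respect to $\mu$. For $f\in C^1_c(\RR^{n+k})$ set
\[
\tn f=\nabla f+\tfrac12f\HH,\qquad Q_\omega(f)=\int|\tn f|^2+\omega^2|x|^2f^2.
\]
Since $\HH$ is normal, $|\tn f|^2=|\nabla f|^2+\frac14|\HH|^2f^2$. Apply \eqref{firstvar} to $fg$ times a constant vector, and to $f^2x$. This gives
\begin{equation} \label{skew}
\int f\,\tn g=-\int g\,\tn f,\qquad 2\int f\,x\cdot\tn f=-n\int f^2.
\end{equation}
The first identity shows that $\tn$ is closable in $L^2$. Hence $Q_\omega$ is closable, and the domain $W\subset L^2$ of its closure does not depend on $\omega$. We define $A_\omega$ as the self-adjoint operator of this closed form. The identities \eqref{skew} extend to $W$, and they imply
\begin{equation} \label{square}
\|\omega xf\pm\tn f\|^2=Q_\omega(f)\mp n\omega\|f\|^2.
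\end{equation}
In particular $A_\omega\ge n\omega$. By cutting off, any $C^1$ function $f$ with $f,\ xf,\ \tn f\in L^2$ belongs to $W$.

\begin{Lem} \label{l:trace}
The spectrum of $A_\omega$ is discrete. Write it, with multiplicity, as $\omega(n+2\gamma_j)$, where $0\le\gamma_0\le\gamma_1\le\cdots$. Then
\[
(1-q)^n\sum_jq^{\gamma_j}\le\Theta\qquad\text{for all }q\in(0,1).
\]
\end{Lem}

\begin{proof}
For $f\in C^1_c$, replacing $f$ by $\sqrt{f^2+\epsilon^2}-\epsilon$ does not increase $Q_\omega$. By lower semicontinuity, $|f|\in W$ and $Q_\omega(|f|)\le Q_\omega(f)$ for all $f\in W$. By the Beurling--Deny criterion \cite[Theorem XIII.50]{RS}, this implies that $e^{-\sigma A_\omega}$ preserves nonnegative functions.

Fix $y\in\RR^{n+k}$, and for $\sigma>0$ let
\[
G_\sigma(x)=\Bigl(\frac{\omega}{2\pi\sinh2\omega\sigma}\Bigr)^{n/2}\exp\Bigl(-\frac{\omega|x-y|^2}{2\sinh2\omega\sigma}-\frac{\omega\tanh\omega\sigma}{2}\bigl(|x|^2+|y|^2\bigr)\Bigr).
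\]
By \eqref{admissible}, $G_\sigma\in W$. The function $\chi=\log G_\sigma$ satisfies
\[
D^2\chi=-\omega\coth(2\omega\sigma)\,I,\qquad \partial_\sigma\chi=|D\chi|^2-n\omega\coth(2\omega\sigma)-\omega^2|x|^2.
\]
Using \eqref{firstvar} with $X=vDG_\sigma$, we obtain
\[
\langle\partial_\sigma G_\sigma,v\rangle+Q_\omega(G_\sigma,v)=\int v\,G_\sigma\,\bigl|D^\perp\chi-\tfrac12\HH\bigr|^2
\]
for $v\in C^1_c$, and by continuity for $v\in W$. The right side is nonnegative when $v\ge0$. Thus $\langle e^{-\sigma'A_\omega}G_\epsilon,G_{\epsilon+\sigma-\sigma'}\rangle$ is nonincreasing in $\sigma'\in[0,\sigma]$. Comparing the endpoints gives $\|e^{-\sigma A_\omega/2}G_\epsilon\|^2\le\langle G_\epsilon,G_{\epsilon+\sigma}\rangle$.

Let $(e_j)$ be an orthonormal basis of $L^2$ and put $f_j=e^{-\sigma A_\omega/2}e_j$. By Parseval's identity,
\[
\sum_j\langle f_j,G_\epsilon\rangle^2\le\langle G_\epsilon,G_{\epsilon+\sigma}\rangle.
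\]
Almost every $y$ has a tangent plane of multiplicity $\theta(y)\ge1$ and is a Lebesgue point of every $f_j$. At such a point, as $\epsilon\to0$, we have $\langle f_j,G_\epsilon\rangle\to\theta(y)f_j(y)$, and the right side tends to $\theta(y)G_\sigma(y)$. Hence $\sum_jf_j(y)^2\le G_\sigma(y)$.

Now integrate in $y$. With $q=e^{-2\omega\sigma}$ and $\omega'=\omega\frac{1-q}{1+q}$,
\[
\tr e^{-\sigma A_\omega}=\sum_j\|f_j\|^2\le\frac{q^{n/2}}{(1-q)^n}\Bigl(\frac{\omega'}{\pi}\Bigr)^{n/2}\int e^{-\omega'|y|^2}\le\frac{q^{n/2}\,\Theta}{(1-q)^n}.
\]
So the spectrum is discrete, and the left side equals $\sum_jq^{\gamma_j+n/2}$.
\end{proof}

Let $\lambda_j=\omega(n+2\gamma_j)$. By the min-max principle, $\lambda_j$ is nondecreasing and $\lambda_j/\omega^2$ is nonincreasing in $\omega$. So $\gamma_j$ is locally Lipschitz in $\omega$, and
\begin{equation} \label{lip}
|\omega\,\partial_\omega\gamma_j|\le\gamma_j+\tfrac n2\qquad\text{almost everywhere.}
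\end{equation}
We will also use Ky Fan's principle: the sum of the lowest $L$ eigenvalues is the minimum of $\sum Q_\omega(f_j)$ over orthonormal families of $L$ functions in $W$.

\begin{Lem} \label{l:sum}
Suppose all the $\gamma_j$ are differentiable at $\omega$, and let $(\phi_j)$ be a corresponding orthonormal basis of real eigenfunctions. Put
\[
\delta_{ij}=\gamma_j-\gamma_i,\qquad w_{ij}=w_{ji}=\frac\omega2\,\Bigl|\int x\,\phi_i\phi_j\Bigr|^2.
\]
Then for every $i$,
\begin{gather*}
\sum_j(1+\delta_{ij})^2w_{ij}=n+\gamma_i,\qquad \sum_j(1-\delta_{ij})^2w_{ij}=\gamma_i,\\
\sum_j(1-\delta_{ij}^2)\,w_{ij}=\omega\,\partial_\omega\gamma_i.
\end{gather*}
\end{Lem}

\begin{proof}
For $\zeta,f,g\in C^1_c$, the field $f\tn g-g\tn f$ is tangential, so
\[
Q_\omega(\zeta f,g)-Q_\omega(f,\zeta g)=\int D\zeta\cdot(f\tn g-g\tn f).
\]
This extends to $f,g\in W$. Take $f=\phi_i$ and $g=\phi_j$. Let $\zeta$ be a coordinate function multiplied by a cutoff $\chi_0(x/\rho)$, and let $\rho\to\infty$. By dominated convergence and \eqref{skew},
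\[
\int\phi_j\,\tn\phi_i=-\omega\,\delta_{ij}\int x\,\phi_i\phi_j.
\]
Thus $\omega x\phi_i\mp\tn\phi_i$ has Fourier coefficients $\omega(1\pm\delta_{ij})\int x\phi_i\phi_j$. The first two formulas follow from Parseval's identity and \eqref{square}. In the same way,
\[
\sum_j(1-\delta_{ij}^2)w_{ij}=\frac{\omega^2\|x\phi_i\|^2-\|\tn\phi_i\|^2}{2\omega}=\omega\|x\phi_i\|^2-\frac{\lambda_i}{2\omega}.
\]
For each $L$, we have $\sum_{j<L}\lambda_j(\omega')\le\sum_{j<L}Q_{\omega'}(\phi_j)$, with equality at $\omega'=\omega$. The derivatives of the two sides therefore agree there. Subtracting consecutive values of $L$ gives $\partial_\omega\lambda_i=2\omega\|x\phi_i\|^2$, and the third formula follows.
\end{proof}

For a $C^1$ function $m$ on $\RR$ and real numbers $u,v$ with $\delta=v-u$, define
\begin{align*}
P_m(u,v)={}&(1+\delta)^2\bigl(m(u+1)+m(u)\bigr)-(1-\delta)^2\bigl(m(u)+m(u-1)\bigr)\\
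&+2(\delta^2-1)\,m'(u).
\end{align*}

\begin{Lem} \label{l:pair}
If $m(\gamma)=(z-\gamma)_+^2$ for some $z\in\RR$, then
\[
P_m(u,v)+P_m(v,u)\le0\qquad\text{for all }u,v.
\]
\end{Lem}

\begin{proof}
By symmetry and translation we may assume that $v=-u=h\ge0$, so $\delta=2h$. The sum $Y=P_m(-h,h)+P_m(h,-h)$ is linear in $m$, and it vanishes when $m$ is even or $m(\gamma)=\gamma$. Up to such functions, $(z-\gamma)_+^2$ equals $-\frac12g(\gamma)$, where $g$ is the odd nondecreasing function
\[
g(\gamma)=(\gamma-|z|)_+^2-(-\gamma-|z|)_+^2.
\]
Therefore
\[
Y=(1+\delta)^2\bigl(g(h)+g(h-1)\bigr)-(1-\delta)^2\bigl(g(h)+g(h+1)\bigr)-2(\delta^2-1)g'(h).
\]
Put $r=h-|z|$ and $\beta=\delta-1$, so that $2r\le\beta+1$. If $r\le0$, then $g(h)=g'(h)=0$ and $g(h-1)\le0\le g(h+1)$, so $Y\le0$. If $r>0$, then
\[
Y=(2+\beta)^2\bigl(r^2+(r-1)_+^2-(r-\beta)_+^2\bigr)-\beta^2\bigl(r^2+(r+1)^2\bigr)-4\beta(2+\beta)r,
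\]
and there are three cases.
\begin{itemize}
\item If $\beta\le r$, then $r\le1$ and $Y=-\beta^2\bigl((2+\beta-r)^2+(r+1)^2\bigr)\le0$.
\item If $\beta>r$ and $r\le1$, then $(2+\beta)r\le3\beta$. So the first term of $Y$ is at most $3\beta(2+\beta)r$, and $Y\le0$.
\item If $\beta>r>1$, then $Y=4(1+\beta)\bigl(1-2r+2r(r-\beta)\bigr)\le0$. \qedhere
\end{itemize}
\end{proof}

We now choose the function to which this will be applied. Fix $d\ge1$. For $\tau>0$ we write, from here on,
\[
q=\tanh\tau,\qquad s=-\log q.
\]
Let $p(y)=e^y$ for $y\le0$ and $p(y)=1+y+\frac12y^2$ for $y\ge0$. Then $p\le e^y$, the function $e^{-y}p(y)$ is nonincreasing, and
\begin{equation} \label{mixture}
p(y)=\frac12\int_0^\infty(y+z)_+^2\,e^{-z}\,dz.
\end{equation}
Define
\begin{align*}
m(\tau,\gamma)&=(1-q)^nq^d\,p\bigl(s(d-\gamma)\bigr),\\
\Lambda m(\tau,\gamma)&=(n+\gamma)\,m(\tau,\gamma+1)+n\,m(\tau,\gamma)-\gamma\,m(\tau,\gamma-1),\\
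S(\tau,\gamma)&=\partial_\tau m(\tau,\gamma)+\Lambda m(\tau,\gamma).
\end{align*}

\begin{Lem} \label{l:tangent}
Let $a=1-q\,p(s)$ and $b=sd\,\bigl(1-q(1+s)\bigr)-a$. Then $a>0$ and $0<b\le sd\,(1-q^2)^2$. For all $\gamma\ge0$ we have $S(\tau,\gamma)\ge0$ and
\[
S(\tau,\gamma)\ge(1-q)^nq^{d-1}\bigl(ad-b(\gamma-d)\bigr).
\]
\end{Lem}

\begin{proof}
Put $y=s(d-\gamma)$ and $g(y)=p(y)-q\,p(y+s)$. We have $\partial_\tau q=1-q^2$, $\partial_\tau s=-(1-q^2)/q$ and $p-p'=\frac12y_+^2$. A direct computation gives
\begin{equation} \label{Sformula}
\frac{S(\tau,\gamma)}{(1-q)^nq^{d-1}}=(1-q^2)\frac{y_+^3}{2s}+(n+\gamma)\,q\,g(y-s)+\gamma\,g(y).
\end{equation}
Since $e^{-y}p(y)$ is nonincreasing, $g\ge0$. So $S\ge0$, and the right side of \eqref{Sformula} is at least
\[
\Psi(y)=(1-q)\frac{y_+^3}{2s}+\Bigl(d-\frac ys\Bigr)g(y).
\]

We claim that the $C^1$ function $\Psi$ is convex. Let $R(u)=e^u-p(u)=\sum_{i\ge3}u_+^i/i!$. For $u\ge0$ the series shows that $uR''\ge2R'$ and $uR'\ge3R$. For $y\ge0$,
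\[
g(y)=q\bigl(R(s)+R'(s)y+\tfrac12R''(s)y^2\bigr),\qquad qR''(s)=1-q.
\]
The cubic terms of $\Psi$ cancel, and the coefficient of $y^2$ is
\[
q\Bigl(\frac d2R''(s)-\frac{R'(s)}{s}\Bigr)\ge0.
\]
For $y\le0$ we have $g(y)=qR(y+s)$. Since $d-y/s\ge1$ and $y+s\le s$,
\[
\Psi''(y)=q\Bigl(\bigl(d-\tfrac ys\bigr)R''(y+s)-\tfrac2sR'(y+s)\Bigr)\ge0.
\]
This proves the claim.

Now $a=qR(s)>0$ and $b=q\bigl(sd\,R'(s)-R(s)\bigr)>0$, while $\Psi(0)=ad$ and $\Psi'(0)=b/s$. The lower bound for $S$ is the statement that $\Psi$ lies above its tangent line at $0$. Finally, $1+s\ge2-q\ge2q-q^3$, so $1-q(1+s)\le(1-q^2)^2$. This gives the upper bound for $b$.
\end{proof}

\begin{Lem} \label{l:source}
For every $\omega_1>0$,
\[
\int_0^\infty\sum_jS\bigl(\tau,\gamma_j(\omega_1e^{2\tau})\bigr)\,d\tau\le\Theta.
\]
\end{Lem}

\begin{proof}
Evaluate the levels at $\omega=\omega_1e^{2\tau}$, and let $T(\tau)=\sum_jm(\tau,\gamma_j)$. Since $0\le m\le(1-q)^nq^\gamma$, Lemma \ref{l:trace} gives $0\le T\le\Theta$.

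On a compact interval of $\tau$, the function $m$ and its first derivatives are bounded by $Ce^{-c\gamma}$ for $\gamma\ge-1$. On such an interval each $\gamma_j+n/2$ changes by at most a fixed factor, by \eqref{lip}. Together with Lemma \ref{l:trace}, this shows that $T$ is locally Lipschitz and can be differentiated term by term almost everywhere:
\[
T'(\tau)=\sum_i\bigl(\partial_\tau m(\tau,\gamma_i)+2\omega\,\partial_\omega\gamma_i\;\partial_\gamma m(\tau,\gamma_i)\bigr).
\]

Fix a value of $\tau$ at which this holds and all levels are differentiable, and write $m=m(\tau,\cdot)$. By Lemma \ref{l:sum},
\[
\sum_jP_m(\gamma_i,\gamma_j)\,w_{ij}=\Lambda m(\gamma_i)-2\omega\,\partial_\omega\gamma_i\;m'(\gamma_i).
\]
The double sum over $i$ and $j$ converges absolutely, because $\sum_j(1+\delta_{ij}^2)w_{ij}=\gamma_i+n/2$. By \eqref{mixture}, $m$ is a positive superposition of functions $(z-\gamma)_+^2$. So Lemma \ref{l:pair} and the symmetry of $w_{ij}$ show that the double sum is nonpositive. Hence
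\[
T'(\tau)\ge\sum_iS(\tau,\gamma_i)\qquad\text{almost everywhere.}
\]
Integrate over compact intervals, and use $S\ge0$ and $0\le T\le\Theta$.
\end{proof}

Lemma \ref{l:source} involves all frequencies $\omega$, while the flow will give us information at only one. In the next lemma we choose $\omega_1$ so that the first-order change of the levels cancels.

\begin{Lem} \label{l:count}
If $\sum_{j<L}\gamma_j(\omega_0)\le Ld$ for some $\omega_0>0$, then
\[
(1-\varepsilon_{n,d})\,L\le\binom{n+d}{n}\Theta.
\]
\end{Lem}

\begin{proof}
Let $\phi_0,\dots,\phi_{L-1}$ be the lowest eigenfunctions at $\omega_0$, and put
\[
c_-=\frac1{2\omega_0}\sum_{j<L}\|\tn\phi_j\|^2,\qquad c_+=\frac{\omega_0}2\sum_{j<L}\|x\phi_j\|^2.
\]
Then $c_-+c_+\le L(d+n/2)$. By Ky Fan's principle, for every $\omega$,
\[
\sum_{j<L}\Bigl(\gamma_j(\omega)+\frac n2\Bigr)\le\frac{\omega_0}{\omega}\,c_-+\frac{\omega}{\omega_0}\,c_+.
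\]
Let $\nu(\tau)=(1-q)^nq^{d-1}b$ and $I_\pm=\int_0^\infty\nu\,e^{\pm2\tau}d\tau$. These integrals are positive and finite by Lemma \ref{l:tangent}. Choose $\omega_1=\omega_0\sqrt{I_-/I_+}$ and evaluate the levels at $\omega_1e^{2\tau}$. Then
\[
\int_0^\infty\nu\sum_{j<L}\Bigl(\gamma_j+\frac n2\Bigr)d\tau\le(c_-+c_+)\sqrt{I_-I_+}\le L\Bigl(d+\frac n2\Bigr)\int_0^\infty\nu\cosh2\tau\,d\tau.
\]
We have $\cosh2\tau-1=2q^2/(1-q^2)$ and $d\tau=dq/(1-q^2)$. With the upper bound for $b$, this yields
\[
\int_0^\infty\nu\sum_{j<L}(\gamma_j-d)\,d\tau\le Ld\,(n+2d)\int_0^1(1-q)^nq^{d+1}s\,dq.
\]
In Lemma \ref{l:source} discard the terms with $j\ge L$, and apply Lemma \ref{l:tangent} to the others. Since $a>0$ and $1/(1-q^2)\ge1$, we obtain
\begin{equation} \label{beta}
\Theta\ge Ld\int_0^1(1-q)^nq^{d-1}\Bigl(1-q\,p(s)-(n+2d)\,q^2s\Bigr)\,dq.
\end{equation}

It remains to estimate this integral. Let
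\[
B(z)=\int_0^1(1-q)^nq^{z-1}dq=\frac{n!}{z(z+1)\cdots(z+n)},\qquad \sigma_r(z)=\sum_{i=0}^n(z+i)^{-r}.
\]
Inserting a factor $s$ or $s^2$ in the integral gives $-B'=B\sigma_1$ or $B''=B(\sigma_1^2+\sigma_2)$, respectively. For $z\ge d+1$ we have $\sigma_1\le\ell$ and $\sigma_2\le1$. Also
\[
\frac{B(d+1)}{B(d)}=e^{-\ell},\qquad\frac{B(d+2)}{B(d+1)}=\frac{d+1}{n+d+2}\le\frac{2d}{n+2d}.
\]
So the integral in \eqref{beta} is at least
\[
B(d)\Bigl(1-e^{-\ell}\bigl(1+\ell+\tfrac12(\ell^2+1)+2d\ell\bigr)\Bigr)=B(d)(1-\varepsilon_{n,d}).
\]
Since $d\cdot B(d)=\binom{n+d}{n}^{-1}$, the lemma follows.
\end{proof}

\section{Proof of finite dimensionality and of the theorems} \label{s:proof}

We return to the flow. When $\mu_t$ is admissible, let $\gamma_j^t$ be its levels at the frequency $\omega=1/(4|t|)$.

\begin{Lem} \label{l:growth}
Let $U\subset\PP_d$ be an $L$-dimensional subspace containing the constants. There are $t_*\le-1$, a constant $C$, and measurable functions $\alpha,\alpha_0\ge0$ on $(-\infty,t_*)$ with the following properties. For almost every $t<t_*$, $\mu_t$ is admissible and
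\[
\sum_{j<L}\gamma_j^t\le\alpha(t),\qquad\gamma_0^t\le\alpha_0(t).
\]
For every $t<t_*$,
\[
\int_t^{t_*}\alpha(t')\,\frac{dt'}{|t'|}\le(L-1)\,d\log|t|+C,\qquad\int_t^{t_*}\alpha_0(t')\,\frac{dt'}{|t'|}\le C.
\]
\end{Lem}

\begin{proof}
Fix a basis of $U$ whose first element is $1$. Let $J_t$ and $K_t$ be the matrices of the quadratic forms
\[
J_t(u)=\int u^2\,\Phi\,d\mu_t,\qquad K_t(u)=\int\bigl(2|\nabla u|^2+u^2|Z_0|^2\bigr)\Phi\,d\mu_t.
\]
By Lemma \ref{l:slices}(b), $J_t$ is nonincreasing in $t$ and $J_t'\le-K_t$ almost everywhere. The null spaces of $J_t$ decrease as $t\to-\infty$, and their intersection is trivial. So $J_t$ is positive definite for all $t\le t_*$, for some $t_*\le-1$.

Lemma \ref{l:slices}(a) gives $J_t(u)\le C_u|t|^d$ for $t\le-1$, and $J_t(1)\le\Theta$. By Hadamard's inequality, $\det J_t\le C|t|^{(L-1)d}$. Put $\alpha(t)=|t|\tr(J_t^{-1}K_t)$. Since $\log\det J_t$ is monotone,
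\[
\int_t^{t_*}\alpha(t')\frac{dt'}{|t'|}\le\log\det J_t-\log\det J_{t_*}\le(L-1)\,d\log|t|+C.
\]

Let $t<t_*$ be such that $\mu_t$ is admissible and $K_t$ is finite, and let $\omega=1/(4|t|)$. For $u\in U$, the function $f=u\sqrt\Phi$ satisfies
\[
\tn f+\omega xf=\sqrt\Phi\,\bigl(\nabla u+\tfrac12uZ_0\bigr).
\]
So $f\in W$, and by \eqref{square},
\[
\frac{Q_\omega(f)-n\omega\|f\|^2}{2\omega}=2|t|\int\bigl(|\nabla u|^2+\tfrac14u^2|Z_0|^2\bigr)\Phi\,d\mu_t\le|t|\,K_t(u).
\]
Sum over a $J_t$-orthonormal basis of $U$. Ky Fan's principle gives $\sum_{j<L}\gamma^t_j\le\alpha(t)$. The same argument, with $U$ replaced by the constants, provides $\alpha_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $U$ be as in Lemma \ref{l:growth}. We may assume $L\ge2$, since $\PP_d$ contains the affine functions. Let $0<\eta\le1$. The averages of $\alpha+\eta^{-1}\alpha_0$ over $(t,t_*)$ with respect to $dt'/|t'|$ have upper limit at most $(L-1)d$ as $t\to-\infty$. Hence $\alpha+\eta^{-1}\alpha_0\le(L-1)d+\eta$ on a set of positive measure. So there is an admissible slice with
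\[
\sum_{j<L}\gamma^t_j\le(L-1)d+\eta\le Ld,\qquad\gamma_0^t\le\eta Ld.
\]
Lemma \ref{l:trace} and the convexity of $\gamma\mapsto q^\gamma$ give
\[
(1-q)^{-n}\Theta\ge q^{\eta Ld}+(L-1)\,q^{d+\eta/(L-1)}.
\]
Letting $\eta\to0$ bounds $L$ by the right side of \eqref{P1}. Thus $\PP_d$ is finite dimensional and \eqref{P1} holds. Now take $U=\PP_d$ and apply Lemma \ref{l:count} to the same kind of slice. This gives \eqref{P2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $N$ be the dimension of the affine hull of $\bigcup_tM_t$. The affine functions form a subspace of $\PP_1$ of dimension $N+1$. Inequality \eqref{main2} is \eqref{P1} with $d=1$ and $q=1/(n+1)$.

Let $\ell=\log(n+2)$. By \eqref{main2}, $N+1\le e(n+1)\Theta$. The function $n+5\log^2(n+2)-e(n+1)$ is concave for $n\ge1$, and it is positive at $n=1$ and at $n=30$. This proves \eqref{main} for $n\le30$.

For $n\ge30$ we have $\ell\ge\log32$, so $\frac12\ell^2+3\ell+\frac32\le\frac32\ell^2$. Therefore $\varepsilon=\varepsilon_{n,1}\le\frac32\ell^2e^{-\ell}\le\frac35$, and
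\begin{equation} \label{numeric}
\frac{n+1}{1-\varepsilon}=n+1+\frac{(n+1)\varepsilon}{1-\varepsilon}\le n+1+\frac{15}4\ell^2\le n+5\ell^2.
\end{equation}
Now \eqref{main} follows from \eqref{P2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Regard the varifold as a Brakke flow that does not move. Its Gaussian density $\Theta$ is the usual density at infinity, by the monotonicity of the area ratios. Take $d=1$, and let $U$ be the space of affine functions, so that $L=N+1$.

Since the slice is now fixed, Lemma \ref{l:growth} controls its levels at all small frequencies. For fixed $\tau$, evaluate the levels at $\omega=e^{2\tau-\xi}$ and average over $\xi\in[0,X]$. As $X\to\infty$, the average of $\gamma_0$ tends to $0$, and the average of $\gamma_1+\dots+\gamma_N$ has upper limit at most $N$.

For $j=0$ we use that $S(\tau,\cdot)$ is continuous and nonnegative. For $1\le j\le N$ we use the affine lower bound of Lemma \ref{l:tangent}. It follows that the average of $\sum_{j\le N}S(\tau,\gamma_j)$ has lower limit at least $S(\tau,0)+N(1-q)^na$. Average Lemma \ref{l:source} over $\omega_1=e^{-\xi}$ and apply Fatou's lemma:
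\[
\Theta\ge\int_0^\infty\bigl(S(\tau,0)+N(1-q)^na\bigr)\,d\tau.
\]
By \eqref{Sformula}, $S(\tau,0)=(1-q)^n\bigl(\frac12(1-q^2)s^2+nqa\bigr)$. Since $\partial_qa=-\frac12s^2$,
\[
S(\tau,0)+n(1-q)^na=-\partial_\tau\bigl((1-q)^na\bigr).
\]
The integral of this over $(0,\infty)$ is $1$. Also $\int_0^\infty(1-q)^na\,d\tau=\kappa_n$, which is positive. Hence $\Theta\ge1+(N-n)\kappa_n$.

Finally, the estimate of the integral in \eqref{beta} gives
\[
\kappa_n\ge\int_0^1(1-q)^na\,dq\ge\frac{1-\varepsilon_{n,1}}{n+1}.
\]
The bound for $\kappa_n^{-1}$ when $n\ge30$ follows from \eqref{numeric}.
\end{proof}

\end{document}
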